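\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Lieb--Thirring inequalities follow from their one-bound-state versions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For any kinetic energy with a positivity preserving semigroup, we show that a
bound on the lowest eigenvalue by a local functional of polynomial growth
implies the same bound, up to a universal factor, for the sum over all
eigenvalues. This yields the critical Lieb--Thirring inequality in every
spectral dimension below two, and a logarithmic one in the plane.
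\end{abstract}

\section{Introduction}

The inequalities of Lieb and Thirring \cite{LT} control the negative
eigenvalues $-E_1\le -E_2\le\ldots$ of $-\Delta-V$ in $L^2(\R^d)$, with
$V\ge0$, through
\begin{equation}\label{LT}
  \sum_j E_j^\gamma\le L_{\gamma,d}\int V(x)^{\gamma+d/2}\,dx .
\end{equation}
If only the term $j=1$ is kept, what remains is a Sobolev inequality.
Remarkably, (\ref{LT}) holds for exactly the same exponents as this
one-bound-state version, namely
\[
  \gamma\ge\tfrac12\ \ (d=1),\qquad \gamma>0\ \ (d=2),\qquad
  \gamma\ge0\ \ (d\ge3).
\]
The critical cases were the hard ones. They are due to Cwikel, Lieb and
Rozenblum \cite{Cw,Li,Ro} for $d\ge3$ and to Weidl \cite{We} for $d=1$. On the
line even the two best constants agree for $1/2\le\gamma\le3/2$. This was
shown for $\gamma=3/2$ in \cite{LT}, for $\gamma=1/2$ by Hundertmark, Lieb and
Thomas \cite{HLT}, and recently for $\gamma=1$ in \cite{RS} and for the
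remaining exponents in \cite{OA}. In general the constants differ \cite{FGL}.

The problem considered here is whether the agreement of the exponents reflects
a general principle. Replace $-\Delta$ by an operator $T\ge0$ on an arbitrary
measure space, and suppose that $E_1^\gamma\le C\int V^p$ for all $V$. Does it
follow that $\sum_jE_j^\gamma\le C'\int V^p$?

For $\gamma=0$ and Markov generators $T$ the answer is yes, as Levin and
Solomyak \cite{LS} proved by the method of Li and Yau \cite{LY}; see also
Grigor'yan and Yau \cite{GY}. For $\gamma>0$ and $p>1$ the question was taken
up by Frank, Lieb and Seiringer \cite{FLS}. Under Beurling--Deny conditions on
$T$ they obtained the weak bound
\begin{equation}\label{weak}
  \sup_j\, jE_j^\gamma\le C'\int V^p ,
\end{equation}
and from it bounds on $\sum_jE_j^{\gamma'}$ for $\gamma'>\gamma$. Their
argument looks at one energy at a time and spends the whole of $\int V^p$ at
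each. It therefore cannot exclude $E_j^\gamma\sim1/j$, and it misses the
exponent $\gamma$ itself. To our knowledge this gap has remained open.

The loss matters precisely in the critical cases, and these have been treated
one by one: Jacobi matrices \cite{HS}, the half-line with a Hardy term
\cite{EF}, regular metric trees \cite{EFK}, the fractional Laplacian on the
line \cite{Fr}, and a logarithmic inequality in the plane \cite{KVW}. Each of
these proofs relies on an explicit resolvent or on the geometry of the space.

Our main result is that the answer is yes whenever $\e^{-tT}$ preserves
positivity. Moreover, $E^\gamma$ may be replaced by any increasing function,
$V^p$ may be replaced by any function of $x$ and $V(x)$ of polynomial growth,
and magnetic fields may be added. Without positivity the answer is no, as an
example in Section~\ref{s3} shows.

The strategy resembles that of \cite{HLT}. There the Birman--Schwinger operators at
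all energies are viewed as one family. A monotonicity lemma links its members,
so that the contributions of successive energies telescope and a single
budget, the trace, is spent only once. The monotone quantities in \cite{HLT}
are partial sums of eigenvalues, and their monotonicity depends on the special
form of the kernel. We use instead the heat flow generated by the
\emph{inverse} of the Birman--Schwinger operator, which is pointwise monotone
in the energy. Its differences at successive energies are non-negative and add
up to at most one. They tell us which part of the potential to charge for
which eigenvalues. The use of this flow at a fixed energy goes back to
\cite{LY}, and cutting it off at a level set, as we shall do, appears in
\cite{GY} and \cite{ABS}.

Our constants are not sharp. For $p=1$, when the resolvent has a continuous
kernel, we come within a factor $4$ of the one-bound-state constant, and for
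the fractional Laplacian on the line we come much closer. We do not decide
whether a Dirac potential is optimal in that last case.

\section{Proof of the main theorem}\label{s2}

Let $(X,m)$ be a $\sigma$-finite measure space. Let $T\ge0$ be self-adjoint in
$L^2(X,m)$, with quadratic form $T[u]$ and form domain $Q$, and assume that
$\e^{-tT}$ is positivity preserving. For a measurable $V:X\to[0,\infty)$ and
$E\ge0$, let $N(E,V)$ be the supremum of the dimensions of subspaces of $Q$
whose non-zero elements satisfy
\begin{equation}\label{bind}
  T[u]+E\int|u|^2\,dm<\int V|u|^2\,dm .
\end{equation}
Put $E_j(V)=\sup\{E\ge0:N(E,V)\ge j\}$, with $\sup\emptyset=0$. These are the
absolute values of the negative min-max levels of $T-V$.

We denote by $\widetilde T$ any self-adjoint operator dominated by $T$, that
is, $|\e^{-t\widetilde T}f|\le\e^{-tT}|f|$. Examples are $T$ itself and its
magnetic versions. Quantities formed with $\widetilde T$ carry a tilde.
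Throughout, $F:[0,\infty)\to[0,\infty)$ is non-decreasing and left-continuous
with $F(0)=0$, and $F(\infty)=\sup F$.

\begin{theorem}\label{main}
Let $p\ge1$. Let $\Phi:X\times[0,\infty)\to[0,\infty]$ be measurable with
$\Phi(x,0)=0$ and $\Phi(x,\lambda v)\le\lambda^p\Phi(x,v)$ for all
$\lambda\ge1$. If
\begin{equation}\label{one}
  F(E_1(V))\le\int\Phi(x,V(x))\,dm(x)\qquad\text{for all }V,
\end{equation}
then, with $C_p=2(2p+1)^4\,\e^{p+4}$,
\begin{equation}\label{all}
  \sum_jF(\widetilde E_j(V))\le C_p\int\Phi(x,V(x))\,dm(x)
  \qquad\text{for all }V.
\end{equation}
\end{theorem}

Exponential growth of $C_p$ is unavoidable. For $-\Delta$ in $\R^d$ with
$\gamma=0$ and $p=d/2$, the semiclassical constant divided by the
one-bound-state constant equals $2(d(d-2)/4)^{d/2}/d!$, which grows like
$(\e/2)^d$ up to a power of $d$.

We first set up the Birman--Schwinger operators. Suppose that $V$ is bounded,
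and let
\[
  Y=\{V>0\},\qquad d\mu=V\,dm,\qquad \cH=L^2(Y,\mu).
\]
In this section $\|\cdot\|$ is the norm of $\cH$. For $E>0$ define
\[
  K_Ef=\big((T+E)^{-1}Vf\big)\big|_Y,\qquad f\in\cH .
\]
If $Q$ is normed by the left side of (\ref{bind}) and $\iota:Q\to\cH$ is the
restriction map, then $K_E=\iota\iota^*$. Thus $K_E$ is bounded, positive and
injective. Its inverse $H_E=K_E^{-1}$ has form domain $\iota Q$ and form
\begin{equation}\label{trace}
  H_E[f]=\min\Big\{T[u]+E\int|u|^2\,dm:\ u\in Q,\ \iota u=f\Big\}.
\end{equation}
We note two facts. The first is clear from (\ref{trace}), and the second holds
because $\iota^*\iota$ and $\iota\iota^*$ are unitarily equivalent off their
kernels.
\begin{itemize}
\item[(i)] $H_E[f]$ is non-decreasing in $E$.
\item[(ii)] $N(E,V)$ is the dimension of the spectral subspace of $H_E$ for
  the interval $[0,1)$. The same holds for $\widetilde N$ and
  $\widetilde H_E$.
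\end{itemize}

Theorem~\ref{main} will follow from a comparison of the eigenvalue sum with
ground state energies of pieces of the potential. For a measurable
$\Omega\subset Y$, let $E_\Omega(V)$ be the supremum of those $E\ge0$ for
which (\ref{bind}) has a solution $u\in Q$ vanishing on $Y\setminus\Omega$.
Clearly
\begin{equation}\label{piece}
  E_\Omega(V)\le E_1(V\one_\Omega).
\end{equation}
A \emph{packing} is a finite family of sets $\Omega_i\subset Y$ and weights
$\theta_i\ge0$ with $\sum_i\theta_i\one_{\Omega_i}\le1$ almost everywhere. Set
\[
  P(V)=\sup_{\text{packings}}\ \sum_i\theta_i\,F(E_{\Omega_i}(V)).
\]
These definitions make sense for unbounded $V$ as well. Note that one and the
same packing has to serve all energies.

\begin{theorem}[Comparison with packings]\label{pack}
For every $V$ and every $p\ge1$,
\begin{equation}\label{upper}
  \sum_jF(\widetilde E_j(V))\le C_p\sup_{\lambda\ge1}\lambda^{-p}P(\lambda V).
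\end{equation}
In the opposite direction, $\sum_jF(E_j(V))\ge\frac12P(V/2)$.
\end{theorem}

\begin{proof}
\emph{Step 1: reductions.} Since the unit sphere of a finite-dimensional space
is compact, $\widetilde E_j(\min(V,n))$ increases to $\widetilde E_j(V)$ as
$n\to\infty$. The truncation leaves $Y$ unchanged and does not increase the
right side of (\ref{upper}). As $F$ is left-continuous, we may assume that $V$
is bounded. It also suffices to bound a finite sum
$S=\sum_{j\le J}F(\widetilde E_j)$ whose terms are all positive.

Let $r=(2p+1)^2$. Assign to each $j\le J$ the power $r^k$, $k\in\Z$, for which
$r^k<F(\widetilde E_j)\le r^{k+1}$. Let $f_1<\ldots<f_L$ be the powers that
occur, and let $n_l$ be the number of indices assigned to $f_l$. By
left-continuity there is an $\varepsilon_l>0$, strictly below all the
$\widetilde E_j$ of the $l$-th group, with $F(\varepsilon_l)>f_l$. Then
$\varepsilon_1<\ldots<\varepsilon_L$ and
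\begin{equation}\label{levels}
  f_{l+1}\ge rf_l,\qquad \widetilde N(\varepsilon_l,V)\ge n_l,\qquad
  S\le r\sum_ln_lf_l .
\end{equation}
We abbreviate $H_l=H_{\varepsilon_l}$.

Next take a strictly positive $g\in L^2(X,m)$ and put
$\omega=(T+\varepsilon_1)^{-1}g$. Then $\omega>0$ almost everywhere. Indeed,
if $0<m(A)<\infty$, the function $(T+\varepsilon_1)^{-1}\one_A$ is
non-negative and non-zero, so $\int_A\omega\,dm>0$. Furthermore,
\[
  \e^{-t(T+\varepsilon_1)}\omega
  =\int_t^\infty\e^{-\tau(T+\varepsilon_1)}g\,d\tau\le\omega .
\]
Multiplication by $\omega$ is a unitary map from $L^2(\omega^2m)$ onto
$L^2(m)$. It commutes with potentials and respects positivity, supports and
domination, so conjugating by it changes neither side of (\ref{upper}). We may
therefore assume that
\begin{equation}\label{markov}
  m(X)<\infty,\quad 1\in D(T),\quad (T+\varepsilon_1)1\ge0,\quad
  \e^{-t(T+\varepsilon_1)}1\le1 .
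\end{equation}
In particular $\mu$ is finite. By the Beurling--Deny criterion
\cite[Section 1.3]{Da}, the form of $T+\varepsilon_1$ does not increase under
the normal contraction $u\mapsto(u-\theta)_+$. Hence (\ref{trace}) gives
\begin{equation}\label{cut}
  H_l[(f-\theta)_+]\le H_l[f]\qquad\text{for real }f\in\iota Q
  \text{ and }\theta\ge0 .
\end{equation}
Lemma~\ref{mono} below, which we assume for the moment, states that for
$0\le f\le1$
\begin{equation}\label{order}
  0\le\e^{-tH_L}f\le\ldots\le\e^{-tH_1}f\le1,\qquad
  |\e^{-t\widetilde H_l}f|\le\e^{-tH_l}f .
\end{equation}

\emph{Step 2: a common time for all energies.} Consider a finite partition of
$Y$ into sets $A$ of positive measure, and let $\Pi$ be the orthogonal
projection in $\cH$ onto the span of the functions $\one_A$. By (ii) and
(\ref{levels}), for each $l$ there are orthonormal
$\varphi_1,\ldots,\varphi_{n_l}$ with
$\|\e^{-p\widetilde H_l/2}\varphi_i\|^2>\e^{-p}$. By (\ref{order}),
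\[
  \sum_A\frac{\|\e^{-pH_l/2}\one_A\|^2}{\mu(A)}
  \ge\big\|\e^{-p\widetilde H_l/2}\,\Pi\big\|_{\mathrm{HS}}^2
  \ge\sum_{i\le n_l}\big\|\Pi\,\e^{-p\widetilde H_l/2}\varphi_i\big\|^2 .
\]
Simple functions are dense in $\cH$, so we can fix a partition for which the
right side is at least $\e^{-p}n_l$ for every $l$. Define
\[
  w_{l,A}(t)=\e^{-tH_l}\one_A,\qquad
  Z(t)=\sum_{l,A}f_l\,\frac{\|w_{l,A}(t)\|^2}{\mu(A)} .
\]
The function $Z$ is bounded and smooth on $(0,\infty)$, and
$Z(p/2)\ge\e^{-p}S/r$.

From now on $t$ is a point at which $t^pZ(t)$ attains its maximum over
$(0,p/2]$, and $\sigma=p/(2t)\ge1$. The derivative of $t^pZ(t)$ at this point
is non-negative. Writing $Z=Z(t)$ and $w_{l,A}=w_{l,A}(t)$, we obtain
\begin{equation}\label{time}
  Z\ge\sigma^p\,\e^{-p}\,\frac Sr,\qquad
  \sum_{l,A}f_l\,\frac{H_l[w_{l,A}]}{\mu(A)}=-\frac12Z'(t)\le\sigma Z .
\end{equation}

\emph{Step 3: telescoping.} Put $w_{L+1,A}=0$ and
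$u_{l,A}=w_{l,A}-w_{l+1,A}$. By (\ref{order}) and the symmetry of
$\e^{-tH_l}$,
\begin{equation}\label{unity}
  u_{l,A}\ge0,\qquad \sum_{l,A}u_{l,A}=\e^{-tH_1}1\le1,\qquad
  \int u_{l,A}\,d\mu\le\mu(A).
\end{equation}
Passing to differences costs little, because the weights $f_l$ grow
geometrically. To see this, let
\[
  b_{l,A}=\frac{\|u_{l,A}\|^2}{\mu(A)},\qquad
  c_{l,A}=\frac{H_l[u_{l,A}]}{\mu(A)},\qquad
  B=\sum_{l,A}f_l\,b_{l,A}.
\]
From $f_l\le f_{l+1}/r$, fact (i) and (\ref{time}) we have
\[
  \sum_{l,A}f_l\,\frac{\|w_{l+1,A}\|^2}{\mu(A)}\le\frac Zr,\qquad
  \sum_{l,A}f_l\,\frac{H_l[w_{l+1,A}]}{\mu(A)}\le\frac{\sigma Z}r .
\]
The triangle inequality now gives
\begin{equation}\label{B}
  B\ge(1-r^{-1/2})^2Z,\qquad
  \sum_{l,A}f_l\,c_{l,A}\le(1+r^{-1/2})^2\sigma Z\le\rho^2\sigma B,
\end{equation}
where $\rho=(1+r^{-1/2})/(1-r^{-1/2})=1+1/p$. Call the pair $(l,A)$
\emph{good} if $c_{l,A}<\rho^3\sigma\,b_{l,A}$. By (\ref{B}) the other pairs
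contribute at most $B/\rho$ to $B$. Hence
\begin{equation}\label{good}
  \sum_{\text{good}}f_l\,b_{l,A}\ge\frac B{p+1}.
\end{equation}

\emph{Step 4: the packing.} For each good pair set
\[
  \theta_{l,A}=\frac{b_{l,A}}{2(p+1)},\qquad
  \Omega_{l,A}=\{u_{l,A}>\theta_{l,A}\}.
\]
Since $\theta_{l,A}\one_{\Omega_{l,A}}\le u_{l,A}$, these form a packing by
(\ref{unity}). Fix a good pair, drop its indices, and let $v=(u-\theta)_+$.
The pointwise inequality $v^2\ge u^2-2\theta u$ and (\ref{unity}) imply
$\|v\|^2\ge\|u\|^2-2\theta\mu(A)=\|u\|^2/\rho$. Together with (\ref{cut}) this
yields
\[
  H_l[v]\le H_l[u]<\rho^3\sigma\|u\|^2\le\lambda\|v\|^2,\qquad
  \lambda=\rho^4\sigma\ge1 .
\]
The function $v$ vanishes on $Y\setminus\Omega$. By (\ref{trace}) we conclude
that $E_\Omega(\lambda V)\ge\varepsilon_l$, and so
$F(E_\Omega(\lambda V))\ge f_l$. Using (\ref{good}), (\ref{B}) and
(\ref{time}) in turn,
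\[
  P(\lambda V)\ge\frac B{2(p+1)^2}
  \ge\frac{2p^2}{(p+1)^2(2p+1)^4}\,\sigma^p\,\e^{-p}S .
\]
Finally $\sigma^p=\rho^{-4p}\lambda^p\ge\e^{-4}\lambda^p$ and
$2p^2/(p+1)^2\ge1/2$. This proves (\ref{upper}).

\emph{Step 5: the lower bound.} Fix a packing and $E>0$, and let $I$ be the
set of indices with $E_{\Omega_i}(V/2)>E$. We claim that
\begin{equation}\label{count}
  \sum_{i\in I}\theta_i\le2N(E,V).
\end{equation}
The finitely many strict inequalities defining $I$ survive a sufficiently high
truncation, so $V$ may be taken bounded. For $i\in I$ there is a unit vector
$\psi_i\in\cH$, supported in $\Omega_i$, with $H_E[\psi_i]<1/2$. If $\Pi_E$ is
the spectral projection of $H_E$ for $[0,1)$, then $\|\Pi_E\psi_i\|^2>1/2$. On
the other hand, for every $f\in\cH$,
\[
  \sum_{i\in I}\theta_i|\langle\psi_i,f\rangle|^2
  \le\sum_{i\in I}\theta_i\int_{\Omega_i}|f|^2\,d\mu\le\|f\|^2 .
\]
Summing over an orthonormal basis of the range of $\Pi_E$ and using (ii) gives
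(\ref{count}). It extends to $E=0$ by letting $E\downarrow0$. Since
$F(a)=\int_{[0,a)}dF$ and $N(E,V)=\#\{j:E_j(V)>E\}$, integration of
(\ref{count}) against $dF(E)$ completes the proof.
\end{proof}

The main theorem is now immediate.

\begin{proof}[Proof of Theorem~\ref{main}]
For any packing and any $\lambda\ge1$, (\ref{piece}) and (\ref{one}) give
\[
  \sum_i\theta_iF(E_{\Omega_i}(\lambda V))
  \le\sum_i\theta_i\int_{\Omega_i}\Phi(x,\lambda V)\,dm
  \le\lambda^p\int\Phi(x,V)\,dm .
\]
Insert this into (\ref{upper}).
\end{proof}

It remains to supply (\ref{order}).

\begin{lemma}[Monotonicity in the energy]\label{mono}
Assume (\ref{markov}) and let $V$ be bounded. If $\varepsilon_1\le E\le E'$,
$t>0$ and $0\le f\le1$, then
\[
  0\le\e^{-tH_{E'}}f\le\e^{-tH_E}f\le1\qquad\text{and}\qquad
  |\e^{-t\widetilde H_E}f|\le\e^{-tH_E}f .
\]
\end{lemma}

\begin{proof}
For $a>0$ let $R_E=(T+E+aV)^{-1}$. If $u=R_EVf$, then
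$\iota u=K_E(f-a\,\iota u)$. Therefore
\begin{equation}\label{res}
  (1+H_E/a)^{-1}f=\big(R_E\,aVf\big)\big|_Y .
\end{equation}
By Trotter's formula $R_E$ is positivity preserving and dominates
$\widetilde R_E$. Hence $R_E-R_{E'}=(E'-E)R_ER_{E'}$ is positivity preserving,
too. From $(T+E+aV)1\ge aV$ we get $R_E\,aV\le1$. Thus the operator
(\ref{res}) preserves the set $\{0\le f\le1\}$, decreases on it as $E$
increases, and dominates its counterpart for $\widetilde T$. These three
properties pass to powers, and so to the strong limit
$\e^{-tH_E}=\lim_n(1+tH_E/n)^{-n}$.
\end{proof}

\section{Application to the critical cases}\label{s3}

We begin by removing the loss of exponent in \cite{FLS}. The endpoint
$q=\infty$ is included.

\begin{corollary}\label{sob}
\emph{(a)} Suppose that $2<q\le\infty$, $0<\theta<1$ and
\[
  \|u\|_q^2\le M\,T[u]^\theta\,\|u\|_2^{2(1-\theta)}\qquad
  \text{for all }u\in Q .
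\]
Let $1/p=1-2/q$ and $\gamma=(1-\theta)p$. Then
\[
  \sum_j\widetilde E_j^{\,\gamma}\le C_pM^p\int V^p\,dm .
\]
\emph{(b)} Suppose that $\|\e^{-tT}\|_{L^1\to L^\infty}\le Mt^{-d/2}$ for all
$t>0$, with some real $0<d<2$. Then
\[
  \sum_j\widetilde E_j^{\,1-d/2}\le C_1M\,\Gamma(1-d/2)\int V\,dm .
\]
\end{corollary}

\begin{proof}
Let $u$ satisfy (\ref{bind}) with $E>0$. In case (a), H\"older's inequality
gives
\[
  E^{1-\theta}\|u\|_q^2\le M\big(T[u]+E\|u\|_2^2\big)\le M\|V\|_p\|u\|_q^2 ,
\]
so $E_1^\gamma\le M^p\int V^p\,dm$. In case (b) the norm of $(T+E)^{-1}$ from
$L^1$ to $L^\infty$ is at most $M\Gamma(1-d/2)E^{d/2-1}$. This gives the same
chain of inequalities with $q=\infty$, $\theta=d/2$ and the constant
$M\Gamma(1-d/2)$. Now apply Theorem~\ref{main}.
\end{proof}

Part (b) needs no metric, no volume doubling and no off-diagonal estimate. For
$T=-d^2/dx^2$ it is Weidl's theorem.

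In the plane (\ref{LT}) fails at the critical exponent $\gamma=0$. The freedom
in the choice of $F$ and $\Phi$ provides a substitute.

\begin{corollary}[Two dimensions]\label{plane}
There is an absolute constant $C$ such that for every real vector potential
$\mathbf A\in L^2_{\mathrm{loc}}(\R^2)$ the negative eigenvalues
$-\widetilde E_j$ of $(-i\nabla+\mathbf A)^2-V$ obey
\[
  \sum_j\frac1{\log(\e+1/\widetilde E_j)}\le C\int_{\R^2}V\log(\e+V)\,dx .
\]
\end{corollary}

\begin{proof}
By the diamagnetic inequality, $T=-\Delta$ dominates the magnetic operator.
The function $\Phi(v)=v\log(\e+v)$ satisfies the growth condition with $p=2$.
It remains to check (\ref{one}) up to a constant. The kernel of
$(-\Delta+E)^{-1}$ is at most $c\log(\e+1/E)+c\log_+(1/|x-y|)$. For
$0<\delta\le1$ and $R>0$ we have
\[
  v\log_+(1/R)\le\delta^{-1}\Phi(v)+\delta R^{-1}\log_+(1/R),
\]
as one sees by separating the cases $v\ge\delta/R$ and $v<\delta/R$. If $V$ is
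bounded and $0<E<E_1(V)$, the Schur test therefore gives
\[
  1<\|K_E\|\le c\log(\e+1/E)\int V\,dx+c\,\delta^{-1}\int\Phi(V)\,dx+c'\delta .
\]
Choose $\delta$ with $c'\delta\le1/2$, use $V\le\Phi(V)$, and let
$E\uparrow E_1$. Unbounded $V$ follow by truncation.
\end{proof}

Sums of this logarithmic type were first bounded by Kova\v r\'\i k, Vugalter
and Weidl \cite{KVW}. For non-radial $V$ their bound involves a mixed norm in
polar coordinates and is not translation invariant. The class $L\log L$ is
familiar from Solomyak's estimates at a fixed energy \cite{So}.

Neither side of Corollary~\ref{plane} can be improved in order. At weak
coupling $1/\log(1/E_1)$ is asymptotic to $\int V/4\pi$ \cite{Si}. Also, for a
large constant $a$ and all small $\eta$, a logarithmic cut-off function shows
that $V=a\eta^{-2}|\log\eta|^{-1}\one_{|x|<\eta}$ has $E_1\ge1$, while
$\int\Phi(V)$ stays bounded.

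\medskip\noindent
\textbf{Remark.} Positivity cannot be dropped from Theorem~\ref{main}. On
$\R\times(\R/\Z)$ let $T$ be the Fourier multiplier with symbol
$n^{-2}+n^6\xi^4$, where $\xi\in\R$, $k\in\Z$ and $n=1+|k|$. The kernel of
$(T+E)^{-1}$ is bounded by $c\sum_k(1+n^2E)^{-3/4}\le c'E^{-1/2}$. Hence
$E_1^{1/2}\le c'\int V$ for every $V$. Now take $\chi\in C_c^\infty(\R)$ with
$\chi=1$ on $[0,1]$, and let $V(x,y)=a\one_{[0,1]}(x)$ with
$a>2\|\chi\|_2^2+\|\chi''\|_2^2$. The operator $T-V$ splits according to $k$,
and $u=\chi(x/n^2)\e^{2\pi iky}$ satisfies (\ref{bind}) with $E=n^{-2}$. Thus
$\sum_jE_j^{1/2}=\infty$, although $V$ is integrable.

\section{Extension to measures, with better constants}\label{s4}

When the form domain consists of continuous functions, the potential may be a
measure, and for $p=1$ monotonicity in the energy can be used more directly.
Let $X$ be a separable metric space and $m$ a Borel measure of full support.
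Keep the assumptions on $T$. Suppose in addition that $Q$, normed by the left
side of (\ref{bind}) with $E>0$, has a continuous reproducing kernel
$G_E(x,y)$ with $G_E(x,x)>0$. Graphs, metric graphs and the operators
$(-d^2/dx^2)^s$ with $1/2<s\le1$ are examples. For a Borel measure $\nu\ge0$
we define $E_j(\nu)$ by putting $\int|u|^2\,d\nu$ on the right side of
(\ref{bind}).

\begin{theorem}\label{four}
Let $W(x)=\sup_{E>0}F(E)\,G_E(x,x)$. Then
\[
  \sum_jF(E_j(\nu))\le4\int W\,d\nu .
\]
\end{theorem}

The potential $a\delta_x$ has the eigenvalue $-E$ exactly when $aG_E(x,x)=1$.
So at no point can $4W$ be replaced by anything smaller than $W$.

\begin{proof}
We may assume that $F\not\equiv0$ and $\int W\,d\nu<\infty$. Then
$\int G_E(x,x)\,d\nu$ is finite for one, and hence for all, $E>0$. So the
operator $K_E$ in $L^2(\nu)$ with kernel $G_E$ is of trace class. Let
$G^\nu_E$ be the reproducing kernel for the form of $T+E+\nu$. As in
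(\ref{res}), it is the kernel of $K_E(1+K_E)^{-1}$. If $E_j>0$, then $K_{E_j}$
has at least $j$ eigenvalues $\ge1$, and therefore
\begin{equation}\label{HS}
  j\le4\iint G^\nu_{E_j}(x,y)^2\,d\nu(y)\,d\nu(x).
\end{equation}

Fix $x$ and put
\[
  z(E)=\frac1{G_E(x,x)},\qquad g_E=z(E)\,G_E(\cdot,x).
\]
Then $z(E)$ is the minimum of the form of $T+E$ subject to $u(x)=1$, and $g_E$
is the unique minimizer. Define $z^\nu(E)$ and $g^\nu_E$ in the same way from
$T+E+\nu$.

These minimizers are non-negative, since the forms do not increase under
$u\mapsto|u|$. They decrease when a positive potential is added. Indeed, let
$g$ and $g'$ be the minimizers for two such forms $h$ and
$h'=h+\int|\cdot|^2\,d\eta$, and let $v=(g'-g)_+$. As $v(x)=0$, we have
$h[g,v]=h'[g',v]=0$. Since $h[f_+,f_-]\le0$ for real $f$, it follows that
\[
  h[v]\le h[g'-g,v]=-\int g'v\,d\eta\le0 ,
\]
so $v=0$. Consequently $0\le g^\nu_E\le g_E$, and both functions decrease with
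$E$.

Evaluating the two forms on the pair $g_E,g_E^\nu$ shows that
\[
  b(E):=z^\nu(E)-z(E)=\int g_E\,g^\nu_E\,d\nu .
\]
Thus $b$ is non-increasing, whereas $z$ is non-decreasing. Fix $J$ with
$E_J>0$ and let $c=\max_{j\le J}\min\{z(E_j),b(E_j)\}$. By the opposite
monotonicities, $c$ lies between $z(E_j)$ and $b(E_j)$ for every $j\le J$. The
function $b\mapsto b/(z+b)^2$ increases on $[0,z]$ and decreases afterwards.
Hence, at $E=E_j$,
\begin{equation}\label{row}
  \int G^\nu_E(x,y)^2\,d\nu(y)=\frac{\int(g_E^\nu)^2\,d\nu}{(z+b)^2}
  \le\frac b{(z+b)^2}\le\frac c{(z+c)^2},
\end{equation}
where $c=c(x)$ does not depend on $j$.

For $0<\tau<F(E_1)$ let $j(\tau)$ be the largest $j\le J$ with $F(E_j)>\tau$.
Then $z(E_{j(\tau)})\ge\tau/W(x)$. By (\ref{HS}) and (\ref{row}),
\[
  \sum_{j\le J}F(E_j)=\int_0^{F(E_1)}j(\tau)\,d\tau
  \le4\int d\nu(x)\int_0^\infty\frac{c(x)\,d\tau}{(\tau/W(x)+c(x))^2}
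  \le4\int W\,d\nu .\qedhere
\]
\end{proof}

For a translation invariant $T$ one may take $F(E)=1/G_E(0,0)$ for $E>0$, so
that $W=1$. On the square lattice $\Z^2$ this function is the
arithmetic-geometric mean of $E$ and $E+8$. We obtain
\[
  \sum_j\mathrm{AGM}(E_j,E_j+8)\le4\sum_{x\in\Z^2}V(x),
\]
a two-dimensional counterpart of the bound of Hundertmark and Simon \cite{HS}.

For the fractional Laplacian on the line, the partial sums of \cite{HLT} can
be used in their original form after a comparison of symbols.

\begin{proposition}\label{frac}
For $T=(-d^2/dx^2)^s$ in $L^2(\R)$ with $1/2<s<1$,
\[
  \sum_jE_j(\nu)^{1-1/(2s)}\le c_s\,\nu(\R),\qquad
  c_s=\frac{\Gamma(s-1/2)}{2\sqrt\pi\,\Gamma(s)} .
\]
\end{proposition}

\begin{proof}
Let $\nu$ be finite. Let $\chi$ be the characteristic function of the
probability density $(2\pi c_s)^{-1}(1+\xi^2)^{-s}$, and let $\cL_\kappa$ be
the operator in $L^2(\nu)$ with kernel $\chi(\kappa(x-y))$. It is
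non-negative and has trace $\nu(\R)$. Denote its ordered eigenvalues by
$\lambda_j(\cL_\kappa)$, and write $E_j=\kappa_j^{2s}$. Since
$|\xi|^{2s}+\kappa^{2s}\ge(\xi^2+\kappa^2)^s$, we have
$K_{\kappa^{2s}}\le c_s\kappa^{1-2s}\cL_\kappa$. Hence
$\kappa_j^{2s-1}\le c_s\lambda_j(\cL_{\kappa_j})$.

Student distributions are self-decomposable \cite{Ha}: for $\kappa'>\kappa$
there is a probability measure $\beta$ with
$\chi(\kappa'x)=\chi(\kappa x)\int\e^{i\xi x}\,d\beta(\xi)$. Thus
$\cL_{\kappa'}$ is an average of unitary conjugates of $\cL_\kappa$. By Ky
Fan's inequality, $\sum_{j\le n}\lambda_j(\cL_\kappa)$ is non-increasing in
$\kappa$. (This way of proving the lemma of \cite{HLT} is from \cite{HLW}.)
Induction on $n$ now gives
\[
  \sum_{j\le n}\lambda_j(\cL_{\kappa_j})\le\sum_{j\le n}\lambda_j(\cL_{\kappa_n})
  \le\nu(\R).\qedhere
\]
\end{proof}

A Dirac potential shows that the best constant is at least
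$1/(2s\sin(\pi/2s))$. The ratio of $c_s$ to this number tends to $1$ at both
ends of the interval $1/2<s<1$, and it is about $1.084$ at $s=3/4$. The same
averaging cannot be applied to the exact resolvent, because Wang and Yin
\cite{WY} have shown that the density proportional to $1/(1+|\xi|^{2s})$ is
not self-decomposable for these $s$. The sharp constant remains open.

\begin{thebibliography}{99}
\small

\bibitem{ABS} S.~Arora, B.~Barak and D.~Steurer:
\textit{Subexponential algorithms for unique games and related problems.}
J.~ACM \textbf{62} (2015), Article 42.

\bibitem{Cw} M.~Cwikel:
\textit{Weak type estimates for singular values and the number of bound states
of Schr\"odinger operators.} Ann.\ of Math.\ \textbf{106} (1977), 93--100.

\bibitem{Da} E.~B.~Davies:
\textit{Heat kernels and spectral theory.} Cambridge University Press, 1989.

\bibitem{EF} T.~Ekholm and R.~L.~Frank:
\textit{Lieb--Thirring inequalities on the half-line with critical exponent.}
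J.~Eur.\ Math.\ Soc.\ \textbf{10} (2008), 739--755.

\bibitem{EFK} T.~Ekholm, R.~L.~Frank and H.~Kova\v r\'\i k:
\textit{Eigenvalue estimates for Schr\"odinger operators on metric trees.}
Adv.\ Math.\ \textbf{226} (2011), 5165--5197.

\bibitem{Fr} R.~L.~Frank:
\textit{Eigenvalue bounds for the fractional Laplacian: A review.}
arXiv:1603.09736.

\bibitem{FGL} R.~L.~Frank, D.~Gontier and M.~Lewin:
\textit{The nonlinear Schr\"odinger equation for orthonormal functions II:
Application to Lieb--Thirring inequalities.}
Comm.\ Math.\ Phys.\ \textbf{384} (2021), 1783--1828.

\bibitem{FLS} R.~L.~Frank, E.~H.~Lieb and R.~Seiringer:
\textit{Equivalence of Sobolev inequalities and Lieb--Thirring inequalities.}
XVIth International Congress on Mathematical Physics, World Scientific, 2010,
523--535.

\bibitem{GY} A.~Grigor'yan and S.-T.~Yau:
\textit{Isoperimetric properties of higher eigenvalues of elliptic operators.}
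Amer.\ J.~Math.\ \textbf{125} (2003), 893--940.

\bibitem{Ha} C.~Halgreen:
\textit{Self-decomposability of the generalized inverse Gaussian and hyperbolic
distributions.} Z.~Wahrsch.\ Verw.\ Gebiete \textbf{47} (1979), 13--17.

\bibitem{HLW} D.~Hundertmark, A.~Laptev and T.~Weidl:
\textit{New bounds on the Lieb--Thirring constants.}
Invent.\ Math.\ \textbf{140} (2000), 693--704.

\bibitem{HLT} D.~Hundertmark, E.~H.~Lieb and L.~E.~Thomas:
\textit{A sharp bound for an eigenvalue moment of the one-dimensional
Schr\"odinger operator.} Adv.\ Theor.\ Math.\ Phys.\ \textbf{2} (1998),
719--731.

\bibitem{HS} D.~Hundertmark and B.~Simon:
\textit{Lieb--Thirring inequalities for Jacobi matrices.}
J.~Approx.\ Theory \textbf{118} (2002), 106--130.

\bibitem{KVW} H.~Kova\v r\'\i k, S.~Vugalter and T.~Weidl:
\textit{Spectral estimates for two-dimensional Schr\"odinger operators with
application to quantum layers.} Comm.\ Math.\ Phys.\ \textbf{275} (2007),
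827--838.

\bibitem{LS} D.~Levin and M.~Solomyak:
\textit{The Rozenblum--Lieb--Cwikel inequality for Markov generators.}
J.~Anal.\ Math.\ \textbf{71} (1997), 173--193.

\bibitem{LY} P.~Li and S.-T.~Yau:
\textit{On the Schr\"odinger equation and the eigenvalue problem.}
Comm.\ Math.\ Phys.\ \textbf{88} (1983), 309--318.

\bibitem{Li} E.~H.~Lieb:
\textit{Bounds on the eigenvalues of the Laplace and Schr\"odinger operators.}
Bull.\ Amer.\ Math.\ Soc.\ \textbf{82} (1976), 751--753.

\bibitem{LT} E.~H.~Lieb and W.~Thirring:
\textit{Inequalities for the moments of the eigenvalues of the Schr\"odinger
Hamiltonian and their relation to Sobolev inequalities.}
Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.

\bibitem{OA} OpenAI:
\textit{Sharp one-dimensional Lieb--Thirring constants.}
Preprint, September 2026, github.com/openai/math.

\bibitem{RS} L.~Read and M.~R.~Schulz:
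\textit{The sharp one-dimensional Lieb--Thirring inequality for the sum of
eigenvalues.} arXiv:2609.10478.

\bibitem{Ro} G.~V.~Rozenblum:
\textit{Distribution of the discrete spectrum of singular differential
operators.} Dokl.\ Akad.\ Nauk SSSR \textbf{202} (1972), 1012--1015.

\bibitem{Si} B.~Simon:
\textit{The bound state of weakly coupled Schr\"odinger operators in one and
two dimensions.} Ann.\ Physics \textbf{97} (1976), 279--288.

\bibitem{So} M.~Solomyak:
\textit{Piecewise-polynomial approximation of functions from
$H^\ell((0,1)^d)$, $2\ell=d$, and applications to the spectral theory of the
Schr\"odinger operator.} Israel J.~Math.\ \textbf{86} (1994), 253--275.

\bibitem{WY} M.~Wang and S.~Yin:
\textit{Self-decomposability of $\alpha$-Cauchy distributions.}
arXiv:2609.18536.

\bibitem{We} T.~Weidl:
\textit{On the Lieb--Thirring constants $L_{\gamma,1}$ for $\gamma\ge1/2$.}
Comm.\ Math.\ Phys.\ \textbf{178} (1996), 135--146.

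\end{thebibliography}
\end{document}
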